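\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exmpl}[thm]{Example}

\newcommand\bG{{\mathbf G}}
\newcommand\bB{{\mathbf B}}
\newcommand\bC{{\mathbf C}}
\newcommand\bH{{\mathbf H}}
\newcommand\bL{{\mathbf L}}
\newcommand\bP{{\mathbf P}}
\newcommand\bQ{{\mathbf Q}}
\newcommand\bR{{\mathbf R}}
\newcommand\bS{{\mathbf S}}
\newcommand\bT{{\mathbf T}}
\newcommand\bU{{\mathbf U}}
\newcommand\bV{{\mathbf V}}
\newcommand\bZ{{\mathbf Z}}
\newcommand\fg{{\mathfrak g}}
\newcommand\fa{{\mathfrak a}}
\newcommand\PP{{\mathbb P}}
\newcommand\GL{\operatorname{GL}}
\newcommand\SL{\operatorname{SL}}
\newcommand\PGL{\operatorname{PGL}}
\newcommand\PSL{\operatorname{PSL}}
\newcommand\PSU{\operatorname{PSU}}
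\newcommand\PGaL{\operatorname{P\Gamma L}}
\newcommand\PGaU{\operatorname{P\Gamma U}}
\newcommand\AGaL{\operatorname{A\Gamma L}}
\newcommand\Aut{\operatorname{Aut}}

\title[Linear groups with solvable stabilizers]
{Structure of linear groups of finite rank with solvable stabilizers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the linear groups, in characteristic other than $2$
and $3$, that are unions of finitely many double cosets of a
solvable subgroup. Apart from a solvable normal subgroup and a
virtually abelian quotient, they are products of quasi-split simple
groups over fields. This is a converse to the Bruhat decomposition.

As an application, the theorems of Huppert and Holt on finite doubly
transitive groups with solvable point stabilizers are extended to
infinite linear groups. Such a group either is a one-dimensional
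semilinear affine group, or normalizes $\PSL_2$ or $\PSU_3$ over a
field.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the problem of classifying infinite doubly
transitive groups. For finite groups, the case of a solvable point
stabilizer was settled before the simple groups were classified.
Huppert \cite{Hu} showed that a solvable doubly transitive group is,
with finitely many exceptions, a group of semilinear affine maps of a
field. Holt \cite{Ho} showed that the non-affine groups with solvable
stabilizers are essentially the groups of Lie type of rank one.

The results that we know for infinite groups require additional
structure. Doubly transitive Lie groups were classified by Tits
(cf.~\cite{Kr}), and algebraic groups by Knop \cite{Kn}. The theory of
Moufang sets, for which see \cite{BDS} and \cite{Gr}, starts from a
normal subgroup of the stabilizer that acts regularly on the other
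points. For abstract linear groups, the closest work deals with
\emph{sharply} doubly transitive actions. Glasner and Gulko
\cite{GG1} and Glauberman, Mann and Segev \cite{GMS} proved that these
are affine when the involutions have fixed points, and there are
non-affine examples otherwise \cite{GG2}.

Our aim is the analog of the theorems of Huppert and Holt for
arbitrary infinite linear groups, with none of these assumptions.
Double transitivity does not pass to subgroups of finite index, so we
are led to a wider question. Say that a subgroup $B$ has {\bf finite
rank} in $\Gamma$ if $B\backslash\Gamma/B$ is finite. A Borel subgroup
of a quasi-split group over a field has finite rank, by the Bruhat
decomposition. We show that this is essentially the only way in which a
solvable subgroup can have finite rank in a linear group that is not
virtually solvable. No Tits system is assumed, and the field has to be
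constructed.

In what follows, $K$ is an algebraically closed field whose
characteristic is not $2$ or $3$, and {\bf linear} means embeddable in
some $\GL_n(K)$. Algebraic groups are written in boldface and are
identified with their $K$-points; ``dense'' refers to the Zariski
topology. The results are false as stated in characteristics $2$ and
$3$ (Example~\ref{ex:sharp}), and we do not treat these.

Section~\ref{s:back} collects the tools and some examples. In
Section~\ref{s:closure} we take a dense subgroup $\Gamma$ of a simple
group $\bG$, with a solvable subgroup $B$ of finite rank, and pass to
the Zariski closure of $B$. As in \cite{GG1}, the closure has a dense
double coset. This does not make it a Borel subgroup, but it turns out
to force $B$ to contain many long root elements. From these we
construct a field $k$ in Section~\ref{s:field}.

In Section~\ref{s:struct} we prove the main result
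(Theorem~\ref{main}): $\bG$ has a quasi-split $k$-form with
$\bG(k)^+\le\Gamma\le\bG(k)$, and the closure of $B$ is a Borel
subgroup. The version for arbitrary linear groups is
Theorem~\ref{general}. The plan of finding a small unipotent subgroup,
reading a field from it, and descending to that field is the one used
by Larsen and Pink \cite{LP} for finite subgroups. Their counting
arguments are not available here, and double cosets take their place.

The doubly transitive groups are classified in Section~\ref{s:two}
(Theorem~\ref{twotrans}). They are subgroups of $\AGaL_1(F)$, or lie
between $\PSL_2(k)$ and $\PGaL_2(k)$, or lie between $\PSU_3$ and
$\PGaU_3$. Unlike the finite case, there are no sporadic exceptions.

\section{Background}\label{s:back}

\subsection{Double cosets}

The subgroup $B$ has finite rank in $\Gamma$ exactly when $\Gamma$ has
finitely many orbits on pairs of points of $\Gamma/B$.

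\begin{rem}\label{perm}
Finite rank is preserved when we replace $B$ by a larger subgroup or by
a subgroup of finite index, when we replace $\Gamma$ by a subgroup
containing $B$, and when we apply a homomorphism.
\end{rem}

\begin{lem}\label{dense}
Suppose $\Gamma$ is dense in a connected algebraic group $\bH$, and $B$
has finite rank in $\Gamma$. If $\bS$ is a closed subgroup containing
$B$, then some double coset $\bS\gamma\bS$ is dense in $\bH$.
\end{lem}
\begin{proof}
Finitely many such double cosets cover $\Gamma$, and $\bH$ is
irreducible.
\end{proof}

\subsection{Results from the theory of algebraic groups}

Our reference is \cite{Bo}. Let $k$ be a subfield of $K$. The closure
of a set of $k$-points is defined over $k$ \cite[AG.14.4]{Bo}. Hence a
morphism of $k$-varieties that sends a dense set of $k$-points to
$k$-points is defined over $k$. If $B$ is dense in a connected group,
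then the terms of its derived and lower central series are dense in the
corresponding terms of that group, which are closed and connected
\cite[\S2]{Bo}.

For a simple $k$-group $\bG$, we write $\bG(k)^+$ for the subgroup
generated by the $k$-points of the unipotent radicals of the parabolic
$k$-subgroups.

\begin{thm}[{\cite{T}, \cite[\S\S6, 8]{BT}}]\label{BT}
Let $\bG$ be an absolutely simple adjoint group, isotropic over an
infinite subfield $k$ of $K$.
\begin{enumerate}
\item If $\bR,\bR^-$ are the unipotent radicals of two opposite proper
parabolic $k$-subgroups, then $\bR(k)$ and $\bR^-(k)$ generate
$\bG(k)^+$.
\item $\bG(k)^+$ is a nonabelian simple group, dense in $\bG$, and
transitive on the minimal parabolic $k$-subgroups. If $\bG$ is
quasi-split, then $\bG(k)/\bG(k)^+$ is abelian.
\item Every automorphism of $\bG(k)^+$ is induced by an automorphism
$\sigma$ of $k$ followed by a $k$-isomorphism ${}^\sigma\bG\to\bG$.
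\end{enumerate}
\end{thm}

\begin{lem}\label{pardense}
If $\bG(k)^+\le\Gamma\le\bG(k)$, then $\Gamma\cap\bQ$ is dense in $\bQ$
for every parabolic $k$-subgroup $\bQ$.
\end{lem}
\begin{proof}
Write $\bQ=\bL\bR$ with a Levi $k$-subgroup $\bL$. The group $\Gamma$
meets the open cell $\bR^-\bL\bR$ in a dense set. The three components
of a point of this set are $k$-points, and the outer two lie in
$\bG(k)^+$. So $\Gamma\cap\bL$ is dense in $\bL$. Also
$\bR(k)\le\Gamma$ is dense in $\bR$.
\end{proof}

\subsection{Long root elements}\label{ss:root}

Let $\bG$ be a simple adjoint group, $\bB=\bT\bU$ a Borel subgroup,
$\Phi$ the root system, and $\theta$ the highest root. A closed
$\bT$-stable subgroup of $\bU$ is the product of the root subgroups
$\bU_\alpha$ that it contains \cite[14.4]{Bo}. For positive roots with
$\alpha+\beta\in\Phi$, the commutators of $\bU_\alpha$ and $\bU_\beta$
have nontrivial components in $\bU_{\alpha+\beta}$, because of our
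assumption on the characteristic.

Let $\fg$ be the Lie algebra of the simply connected cover of $\bG$,
modulo its center. It is an irreducible $\bG$-module, $\bG$ is a closed
subgroup of $\GL(\fg)$, and $\fg$ has a nondegenerate invariant
symmetric form; cf.~\cite{St}. We normalize the form by
$(e_\theta,e_{-\theta})=1$, for a Chevalley basis. In type $A$ it is the
trace form.

A {\bf long root vector} is a $\bG$-conjugate $e$ of $e_\theta$. It
determines a root subgroup $\bZ_e=\{x_e(a):a\in K\}$, with
$x_{ce}(a)=x_e(ca)$ and $gx_e(a)g^{-1}=x_{ge}(a)$. Put
$$u(a)=\begin{pmatrix}1&a\\0&1\end{pmatrix},\qquad
v(a)=\begin{pmatrix}1&0\\a&1\end{pmatrix}.$$

\begin{rem}\label{sl2}
Let $e,f$ be long root vectors with $(e,f)=1$. By the Bruhat
decomposition, the pair $(e,f)$ is conjugate to
$(e_\theta,e_{-\theta})$. This gives the following facts.
\begin{enumerate}
\item There is a homomorphism $\iota_{e,f}\colon\SL_2\to\bG$ sending
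$u(a)$ to $x_e(a)$ and $v(a)$ to $x_f(a)$. We write $\lambda_{e,f}(t)$
for the image of $\operatorname{diag}(t,t^{-1})$.
\item The parabolic subgroup defined by the cocharacter
$\lambda_{e,f}$ is the normalizer of $\bZ_e$. Its unipotent radical
$\bR$ fixes $e$, and acts simply transitively on the long root vectors
$f'$ with $(e,f')=1$.
\item $\bR/\bZ_e$ is a vector group on which $\lambda_{e,f}(t)$ acts as
the scalar $t$.
\end{enumerate}
\end{rem}

\subsection{Examples}

\begin{exmpl}\label{ex:bruhat}
Let $\bG$ be quasi-split over $k$, with Borel $k$-subgroup $\bB$, and
let $\bG(k)^+\le\Gamma\le\bG(k)$. Then $\Gamma\cap\bB$ is solvable, and
its double cosets correspond to the elements of the relative Weyl
group. There are exactly two of them when $\bG$ has $k$-rank one, that
is, when $\bG(k)^+$ is $\PSL_2(k)$ or $\PSU_3(\ell/k)$. The latter is
the group of an isotropic hermitian form in three variables over a
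quadratic extension $\ell/k$.
\end{exmpl}

\begin{exmpl}\label{ex:sharp}
Neither of our hypotheses can be omitted.
\begin{enumerate}
\item Without a condition on the stabilizer, there are the non-affine
sharply doubly transitive subgroups of $\SL_3(\mathbb R)$ of
\cite{GG2}.
\item The Suzuki groups in characteristic $2$ and the small Ree groups
in characteristic $3$ are doubly transitive with solvable stabilizers.
So is the group generated by $u(L)$ and $v(L)$, acting on
$L\cup\{\infty\}$, where $k$ has characteristic $2$ and
$k^2\subseteq L\subseteq k$ is a $k^2$-subspace; cf.~\cite{Ti}. Here
$L$ need not be a field.
\end{enumerate}
\end{exmpl}

\section{The Zariski closure of the stabilizer}\label{s:closure}

Until the end of Subsection~\ref{ss:borel}, $\bG$ is a simple adjoint
group, $\Gamma$ is a dense subgroup, and $B$ is a virtually solvable
subgroup of finite rank in $\Gamma$. Let $\bS$ be the identity
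component of the closure of $B$. By Remark~\ref{perm} we may replace
$B$ by $B\cap\bS$, so that $B$ is dense in the connected solvable group
$\bS$. Choose the Borel subgroup $\bB=\bT\bU$ so that
$\bS=\bT_1\bU_1$, where $\bT_1\le\bT$ is a torus and $\bU_1\le\bU$.

\subsection{The missing weights}

The group $\bU_1$ need not be a product of root subgroups, since its
coordinates may be identified with one another, even through powers of
the Frobenius map. We record all of these possibilities in a single
rational vector space.

\begin{defn}
Let $\Xi$ be the group of those characters $\chi$ of $\bT$ for which
there is a nonzero rational function $f$ on $\bU$ with
$$f(yx)=f(y)\quad(x\in\bU_1),\qquad
f(aya^{-1})=\chi(a)f(y)\quad(a\in\bT_1).$$
The space of {\bf missing weights} is $W=\Xi\otimes\mathbb Q$.
\end{defn}

Taking $f=1$, we see that $\Xi$ contains the characters that are
trivial on $\bT_1$. Write $\chi^*=-w_0\chi$, where $w_0$ is the longest
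element of the Weyl group. This involution permutes the simple roots
and fixes $\theta$.

\begin{prop}\label{W}
{\ }
\begin{enumerate}
\item $W\cap W^*=0$.
\item If $\alpha$ is a positive root outside $W$, then
$\bU_\alpha\le[\bS,\bS]$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) Otherwise there is $\chi\neq0$ with both $\chi^*$ and $\chi$ in
$\Xi$. Let $f_1$ and $f_2$ be the corresponding functions. Fix a
representative $\dot w$ of $w_0$. An element of the big cell can be
written uniquely as $g=y_1^{-1}\dot w\,t\,y_2$, with $y_i\in\bU$ and
$t\in\bT$. Put
$$F(g)=f_1(y_1)\,\chi(t)\,f_2(y_2).$$
This rational function is not constant, and it is invariant under left
and right multiplication by $\bU_1$. For $a,b\in\bT_1$ we have
$$agb=(ay_1a^{-1})^{-1}\,\dot w\,
\bigl(\dot w^{-1}a\dot w\;t\,b\bigr)\,(b^{-1}y_2b).$$
The three factors of $F$ are thus multiplied by $\chi^*(a)$, by
$\chi^*(a)^{-1}\chi(b)$, and by $\chi(b)^{-1}$. So $F$ is invariant
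under $\bS\times\bS$, contrary to Lemma~\ref{dense}.

(2) The variety $\bU/\bU_1$ is affine, and its coordinate ring is
spanned by eigenfunctions of $\bT_1$. If one of these were not constant
on $\bU_\alpha$, its weight would be the restriction of $m\alpha$ for
some $m>0$, giving $\alpha\in W$. Hence $\bU_\alpha\le\bU_1$. Since
$\alpha$ is nontrivial on $\bT_1$, we get
$\bU_\alpha=[\bT_1,\bU_\alpha]\le[\bS,\bS]$.
\end{proof}

\begin{exmpl}
A dense double coset does not imply $W=0$. In $\PGL_3$, the stabilizer
of an ordered pair of points of the plane is connected and solvable of
dimension $4$. It has a dense double coset, because any two quadruples
in general position are equivalent. Here $W$ is spanned by one simple
root. Such subgroups will be excluded only in Theorem~\ref{main}, once
the field is known.
\end{exmpl}

\subsection{Root elements in the stabilizer}

In type $A_{n-1}$ we write $\bG=\PGL(E)$ with $E=K^n$. For
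$0\neq\varphi\in E^*$ and $w\in\ker\varphi$, let
$\tau(w,\varphi)=1+w\otimes\varphi$ be the transvection
$y\mapsto y+\varphi(y)w$.

\begin{lem}\label{cent}
Let $\bC$ be the centralizer in $\bU$ of all the $\bU_\alpha$ with
$\alpha>0$ and $\alpha\notin W$.
\begin{enumerate}
\item If $\bG$ is not of type $A_{n-1}$ with $n\ge3$, then
$\bC=\bU_\theta$.
\item In type $A_{n-1}$ with $n\ge3$, after applying a graph
automorphism if necessary, $\bC$ consists of transvections
$\tau(w,\varphi)$, where $\ker\varphi$ is the hyperplane fixed by
$\bB$.
\end{enumerate}
\end{lem}
\begin{proof}
The group $\bC$ is $\bT$-stable, so it is the product of the
$\bU_\beta$ for $\beta$ in some set $\Theta$ containing $\theta$. If
$\delta\in W$ and $\alpha\notin W$, then $i\delta+j\alpha\notin W$ for
all $j>0$. By the commutator formula, $\bU_\delta$ therefore normalizes
$\bC$ for every positive root $\delta\in W$. The other positive root
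subgroups centralize $\bC$. So $\bC$ is normal in $\bU$, and $\Theta$
contains every root obtained from one of its members by adding a
positive root. Note also that if $\alpha$ is simple and
$\theta-\alpha\in\Theta$, then $\alpha\in W$, since $\bU_\alpha$ does
not centralize $\bU_{\theta-\alpha}$.

(1) If $\Theta\neq\{\theta\}$, then by adding simple roots we find a
simple root $\alpha$ with $\theta-\alpha\in\Theta$. Thus $\alpha\in W$.
But in these types there is at most one simple root $\alpha$ for which
$\theta-\alpha$ is a root. Hence $\alpha^*=\alpha$, contrary to
Proposition~\ref{W}(1).

(2) The involution interchanges $\alpha_1$ and $\alpha_{n-1}$, so we
may assume that $\alpha_{n-1}\notin W$. Then
$\theta-\alpha_{n-1}=\varepsilon_1-\varepsilon_{n-1}$ is not in
$\Theta$. This root is obtained by adding positive roots to any
positive root $\varepsilon_i-\varepsilon_j$ with $j<n$. So all the
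roots in $\Theta$ belong to the last column.
\end{proof}

\begin{prop}\label{V}
There is a nontrivial closed connected subgroup $\bV\le\bC$ in which
$B\cap\bV$ is dense.
\end{prop}
\begin{proof}
Since $\theta\notin W$, the unipotent group $[\bS,\bS]$ is nontrivial.
Let $\bV$ be the last nontrivial term of its lower central series. The
corresponding term for $[B,B]$ is dense in $\bV$. Finally, $\bV$ is
central in $[\bS,\bS]$, so $\bV\le\bC$ by Proposition~\ref{W}(2).
\end{proof}

\section{Recovering the field}\label{s:field}

\begin{defn}
Let $k$ be an infinite subfield of $K$. A long root vector $e$ is
{\bf $k$-rational for $\Gamma$} if $x_e(k)\le\Gamma$, and
$(e,\gamma e)\in k$ for all $\gamma\in\Gamma$.
\end{defn}

We produce such a vector in each case of Lemma~\ref{cent}. Both
arguments reduce to the projective line, so we treat it first.

\subsection{The projective line}

\begin{lem}\label{squares}
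If $k$ is an infinite subfield of $K$ and $z\in K\setminus k$, then the
elements $(z+t)^2$, $t\in k$, lie in infinitely many cosets of
$k^\times$.
\end{lem}
\begin{proof}
Fix $s\in k$. The elements $\rho_t=(z+t)/(z+s)$, for $t\ne s$, lie
outside $k$ and in distinct cosets of $k^\times$. If $\rho_t^2\in k$,
then $k(z)=k(\rho_t)$ is a quadratic extension, and $\rho_t$ has trace
zero. This determines its coset. So each coset of $k^\times$ contains
$(z+t)^2$ for at most two values of $t$.
\end{proof}

\begin{prop}\label{line}
Suppose $\Delta\le\PGL_2(K)$ does not fix $\infty$, its stabilizer
$\Delta_\infty$ has finite rank, and $A=\{a:u(a)\in\Delta\}$ is
infinite. Then, after an affine change of coordinate,
$$\PSL_2(k)\le\Delta\le\PGL_2(k)$$
for some infinite subfield $k$ of $K$.
\end{prop}
\begin{proof}
Let $\Lambda$ be the group of the multipliers $\mu$ of the maps
$x\mapsto\mu x+\nu$ in $\Delta_\infty$. Thus $\Lambda A=A$. For
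$\gamma\in\Delta\setminus\Delta_\infty$, represented by a matrix with
lower left entry $c$, put $\delta(\gamma)=\det(\gamma)/c^2$.
Multiplying $\gamma$ on either side by an element of $\Delta_\infty$
multiplies $\delta(\gamma)$ by an element of $\Lambda$. So the values
of $\delta$ lie in finitely many cosets of $\Lambda$. Matrix
multiplication gives
\begin{equation}\label{delta}
\delta\bigl(\gamma_1u(a)\gamma_2\bigr)=
\frac{\delta(\gamma_1)\,\delta(\gamma_2)}
{(a+\gamma_2\infty-\gamma_1^{-1}\infty)^2}
\end{equation}
for $a\in A$ and $\gamma_i\in\Delta\setminus\Delta_\infty$, whenever
the denominator is nonzero.

Taking $\gamma_1=\gamma_2^{-1}$, we see that the squares of the nonzero
elements of $A$ lie in finitely many cosets of $\Lambda$. In particular
$\Lambda$ is infinite. Let $k$ be the ring generated by $\Lambda$, so
that $A$ is a $k$-module. For nonzero $r\in k$ and $a\in A$, two of the
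elements $(r^ia)^2$ lie in the same coset. Hence a positive power of
$r$ is in $\Lambda$, and $k$ is a field.

If $a,b\in A$ and $b\neq0$, then $a+tb\in A$ for all $t\in k$. So
$a/b\in k$, by Lemma~\ref{squares}. After rescaling the coordinate we
have $A=k$.

Now \eqref{delta} and Lemma~\ref{squares} show that
$\gamma_2\infty-\gamma_1^{-1}\infty\in k$ for all $\gamma_1,\gamma_2$.
The finite points of the orbit $\Delta\infty$ therefore form one coset
of $k$. After a translation, $\Delta\infty=\PP^1(k)$. Thus
$\Delta\le\PGL_2(k)$. Since $\Delta$ contains $u(k)$ and is transitive
on $\PP^1(k)$, it contains $\PSL_2(k)$.
\end{proof}

\begin{cor}\label{pair}
Suppose $\Delta\le\PGL_2(K)$, and $\Delta_\infty$ has finite rank. Let
$A_+$ and $A_-$ be additive subgroups of $K$, with $A_+$ infinite and
$A_-\ne0$. Assume that $u(A_+)$ is a normal subgroup of
$\Delta_\infty$, and that $v(A_-)$ is a normal subgroup of $\Delta_0$.
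Then $A_+=ck$ and $A_-=c^{-1}k$, for some infinite subfield $k$ and
some $c\in K^\times$.
\end{cor}
\begin{proof}
Proposition~\ref{line} applies. The point $0$ is fixed by a nontrivial
unipotent element of $\Delta$, so it is a $k$-point in the new
coordinate. We may therefore take the change of coordinate to be a
rescaling. It turns $A_+$ and $A_-$ into nonzero subgroups of $k$ that
are stable under multiplication by squares. The squares generate $k$
additively.
\end{proof}

Note that $k=\{r\in K:rA_+\subseteq A_+\}$ is determined by $A_+$.

\subsection{Long root subgroups}

\begin{prop}\label{case1}
In case {\rm(1)} of Lemma~\ref{cent}, a multiple of $e_\theta$ is
$k$-rational for $\Gamma$, for some infinite subfield $k$.
\end{prop}
\begin{proof}
Put $e=e_\theta$ and $A_+=\{a:x_e(a)\in\Gamma\}$. This group is
infinite by Proposition~\ref{V}. Since $B$ normalizes $\bZ_e$, there
are finitely many $\Gamma$-orbits on pairs of $\Gamma$-conjugates of
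$\bZ_e$.

Take any $\gamma\in\Gamma$ with $d=(e,\gamma e)\neq0$; such elements
exist by density. Let $f=d^{-1}\gamma e$, and let $\Sigma$ be the image
of $\iota_{e,f}$. The normalizer of $\Sigma$ in $\Gamma$ acts on
$\Sigma$ through a subgroup $\Delta$ of $\PGL_2(K)$. The points of
$\PP^1$ correspond to the maximal unipotent subgroups of $\Sigma$, with
$\infty$ corresponding to $\bZ_e$ and $0$ to $\bZ_f$. Any two of these
subgroups generate $\Sigma$. Hence an element of $\Gamma$ that carries
one pair of distinct points of $\Delta\infty$ to another normalizes
$\Sigma$. It follows that $\Delta_\infty$ has finite rank in $\Delta$.

We have $\Gamma\cap\bZ_e=x_e(A_+)$ and
$\Gamma\cap\bZ_f=x_{\gamma e}(A_+)=x_f(dA_+)$. The images of these
groups are normal in $\Delta_\infty$ and $\Delta_0$ respectively. By
Corollary~\ref{pair}, $A_+=ck$ and $dA_+=c^{-1}k$. The field $k$
depends only on $A_+$, so $k$ and $c$ can be chosen independently of
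$\gamma$. Then $x_{ce}(k)\le\Gamma$, and
$(ce,\gamma\,ce)=c^2d\in k$.
\end{proof}

\subsection{Transvections}

In case (2), we do not yet know that $\Gamma$ meets $\bU_\theta$. The
transvections in $B$ have a common axis, but their centers may vary. We
use an element of a copy of $\SL_2$ to isolate one center.

\begin{prop}\label{case2}
In case {\rm(2)} of Lemma~\ref{cent}, some vector $w_0\otimes\varphi$
is $k$-rational for $\Gamma$, for some infinite subfield $k$.
\end{prop}
\begin{proof}
Let $\tilde\Gamma$ be the preimage of $\Gamma$ in $\GL(E)$. For
$\psi\in\tilde\Gamma\varphi$, put
$$\fa_\psi=\{w\in\ker\psi:\tau(w,\psi)\in\tilde\Gamma\}.$$
This is an additive group, and $\fa_{g\psi}=g\fa_\psi$ for
$g\in\tilde\Gamma$. Call $\psi$ \emph{admissible} if
$\psi(\fa_\varphi)$ is infinite and $\varphi(\fa_\psi)\neq0$.

Admissible elements exist. Indeed, Proposition~\ref{V} gives a
nontrivial closed connected subgroup $\mathfrak v$ of $\ker\varphi$ in
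which $\mathfrak v\cap\fa_\varphi$ is dense. By density of $\Gamma$, we
can choose $g\in\tilde\Gamma$ such that $g\varphi$ does not vanish on
$\mathfrak v$, and $\varphi$ does not vanish on $g\mathfrak v$. Then
$g\varphi$ is admissible.

For admissible $\psi$, let $\Delta$ be the group induced on the line
$\PP(K\varphi+K\psi)$ by its stabilizer in $\Gamma$. Take
$\infty=[\varphi]$ and $0=[\psi]$. Since $B$ fixes $[\varphi]$, and any
two points span the line, $\Delta_\infty$ has finite rank in $\Delta$.
In the basis $\varphi,\psi$, the transvections $\tau(w,\varphi)$ and
$\tau(w',\psi)$ act as $u(-\psi(w))$ and $v(-\varphi(w'))$.
Corollary~\ref{pair} gives an infinite field $k_\psi$, and
$c\in K^\times$, with
\begin{equation}\label{lines}
\psi(\fa_\varphi)=c\,k_\psi,\qquad \varphi(\fa_\psi)=c^{-1}k_\psi.
\end{equation}
The field $k_\psi$ depends only on the $\Gamma$-orbit of the pair
$([\varphi],[\psi])$. So only finitely many fields occur. Choose $\psi$
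such that $k=k_\psi$ is maximal among them, and rescale $\psi$ so that
$c=1$.

The transvections $\tau(\fa_\varphi,\varphi)$ and
$\tau(\fa_\psi,\psi)$ generate a group that fixes
$E_0=\ker\varphi\cap\ker\psi$ pointwise and induces $\SL_2(k)$ on
$K\varphi+K\psi$. Take an element $h$ of this group with
$h\varphi=2\varphi$ and $h\psi=\frac12\psi$. It acts as $2$ on
$\ker\varphi/E_0$. Hence there is $w_0\in\ker\varphi$ with $hw_0=2w_0$
and $\psi(w_0)=1$. For $w\in\fa_\varphi$ we have
$h\tau(w,\varphi)h^{-1}=\tau(2hw,\varphi)$. Therefore
$$2\psi(w)w_0=2hw-2w\in\fa_\varphi .$$
Thus $kw_0\subseteq\fa_\varphi$, which says that $x_e(k)\le\Gamma$ for
$e=w_0\otimes\varphi$.

Finally, let $g\in\tilde\Gamma$ and $\psi'=g\varphi$. Then
$(e,ge)=\psi'(w_0)\,\varphi(gw_0)$. Suppose this is nonzero. Then
$\psi'$ is admissible, and the $k_{\psi'}$-line $\psi'(\fa_\varphi)$
contains $k\,\psi'(w_0)$. So $k\subseteq k_{\psi'}$, and equality holds
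by maximality. Now \eqref{lines}, applied to $\psi'$, gives
$(e,ge)\in k$.
\end{proof}

\subsection{Summary}

In both cases we have obtained the following.

\begin{cor}\label{summary}
There are an infinite subfield $k$ of $K$ and a long root vector $e$
that is $k$-rational for $\Gamma$. Moreover, some proper parabolic
subgroup of $\bG$ contains both $B$ and the normalizer of $\bZ_e$.
\end{cor}
\begin{proof}
For the last assertion, take the normalizer of $\bU_\theta$ in case
(1), and the stabilizer of $[\varphi]$ in case (2).
\end{proof}

\section{The structure theorem}\label{s:struct}

\subsection{Descent and generation}

The next result does not use $B$. Its first half is a familiar descent
argument, as in \cite{V}. Its second half belongs to the theory of
groups generated by root subgroups \cite{Ti}; density allows a short
direct proof.

\begin{prop}\label{gen}
If $e$ is $k$-rational for $\Gamma$, then $\bG$ has a $k$-form such
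that $\bG(k)^+\le\Gamma\le\bG(k)$. The normalizer of $\bZ_e$ is a
parabolic $k$-subgroup.
\end{prop}
\begin{proof}
Since $\fg$ is irreducible, the orbit $\Gamma e$ contains a basis of
$\fg$. The form takes its values on $\Gamma e$ in $k$, and is
nondegenerate. So every element of $\Gamma e$ is a $k$-linear
combination of this basis. Thus $\Gamma$ consists of matrices over $k$.
Its closure $\bG$ is defined over $k$, and $\Gamma\le\bG(k)$. The
isomorphism $x_e$ onto $\bZ_e$ is defined over $k$, so
$\bZ_e(k)=x_e(k)\le\Gamma$.

For $\gamma\in\Gamma$ with $(e,\gamma e)\ne0$, put
$f_\gamma=\gamma e/(e,\gamma e)$. Then
$x_{f_\gamma}(k)=\gamma x_e(k)\gamma^{-1}\le\Gamma$. Hence
$\iota_{e,f_\gamma}$ maps $\SL_2(k)$ into $\Gamma$, and is defined over
$k$. Fix one such vector $f$, and put $\lambda=\lambda_{e,f}$. The
opposite parabolic subgroups given by $\lambda$ and $\lambda^{-1}$ are
defined over $k$. Let $\bR$ and $\bR^-$ be their unipotent radicals.

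By Remark~\ref{sl2}, $f_\gamma=r_\gamma f$ for a unique
$r_\gamma\in\bR$. These elements are dense in $\bR$, since $\Gamma$ is
dense in $\bG$. We have
$\lambda_{e,f_\gamma}=r_\gamma\lambda r_\gamma^{-1}$, and so
$$r_\gamma\,\lambda(2)\,r_\gamma^{-1}\,\lambda(2)^{-1}
\in\Gamma\cap\bR .$$
In the vector group $\bR/\bZ_e$, this element is the negative of the
image of $r_\gamma$. Thus the image of $\Gamma\cap\bR$ is dense in
$\bR/\bZ_e$. It is a $k$-subspace of $(\bR/\bZ_e)(k)$, being stable
under $\lambda(k^\times)$. It is therefore the whole space, and
$\bR(k)\le\Gamma$.

Conjugating by a Weyl element of $\iota_{e,f}(\SL_2(k))$, we also get
$\bR^-(k)\le\Gamma$. We conclude by Theorem~\ref{BT}(1).
\end{proof}

\subsection{The Borel subgroup}\label{ss:borel}

\begin{thm}\label{main}
Let $\Gamma$ be a dense subgroup of a simple adjoint group $\bG$ over
$K$, and let $B$ be a virtually solvable subgroup with
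$B\backslash\Gamma/B$ finite. Then $\bG$ has a quasi-split form over an
infinite subfield $k$ of $K$, such that
$$\bG(k)^+\le\Gamma\le\bG(k).$$
The closure of $B$ is a Borel $k$-subgroup of $\bG$.
\end{thm}
\begin{proof}
Corollary~\ref{summary} and Proposition~\ref{gen} provide $k$ and the
two inclusions. The group $\bS$ is defined over $k$, being the closure
of a set of $k$-points. It remains to show that $\bS$ is a Borel
subgroup. The original $B$ then lies in $\bS$, since it normalizes
$\bS$. We argue by induction on $\dim\bG$, and write $k_s$ for the
separable closure of $k$ in $K$.

\emph{Step 1: $\bS$ lies in a Borel $k$-subgroup.} The parabolic
subgroup of Corollary~\ref{summary} contains a parabolic $k$-subgroup,
namely the normalizer of $\bZ_e$. It is therefore defined over $k_s$,
and the intersection $\bQ$ of its Galois conjugates is a proper
parabolic $k$-subgroup containing $\bS$.

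Let $\bL_1,\dots,\bL_m$ be the simple adjoint quotients of $\bQ$; they
are defined over $k_s$. By Lemma~\ref{pardense} and Remark~\ref{perm},
the images of $\Gamma\cap\bQ$ and $B$ in each $\bL_j$ satisfy the
hypotheses of the theorem. By induction, the image of $\bS$ in $\bL_j$
is a Borel subgroup, and it is defined over $k_s$. Hence exactly one
Borel subgroup $\bB'$ of $\bQ$ contains $\bS$. It is defined over $k_s$
and is Galois-stable, so it is defined over $k$.

\emph{Step 2: $\bS$ contains a maximal torus of $\bG$.} The group
$\Gamma\cap\bB'$ is dense in $\bB'$, and $B$ has finite rank in it.
Pass to the quotient of $\bB'$ by its unipotent radical. In an abelian
group, finite rank means finite index. So $\bS$ maps onto this torus.

\emph{Step 3: $\bS=\bB'$.} Choose a maximal $k$-torus of $\bS$, and
take roots with respect to this torus and $\bB'$. Then $\bS$ is the
product of the torus and a Galois-stable set of root subgroups. Suppose
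a simple root is absent from this set. Its Galois orbit $I$ is then
absent, and $I$ defines a parabolic $k$-subgroup $\bP_I\supseteq\bB'$.

The connected components of $I$ in the Dynkin diagram have type $A_1$
or $A_2$. So $\bP_I$ has a quotient $\PGL_2$ or $\PGL_3$ in which the
image of $\bS$ contains no simple root subgroup. This image has
dimension at most $1$ or $3$ respectively. It cannot have a dense
double coset, since $2\cdot1<3$ and $2\cdot3<8$. This contradicts
Lemmas~\ref{pardense} and~\ref{dense}. Hence $\bS$ contains all the
simple root subgroups, and $\bS=\bB'$.
\end{proof}

\subsection{Arbitrary linear groups}\label{ss:arb}

For a linear group $\Gamma$, let $\Gamma^0$ be its intersection with
the identity component of its closure. Let $\pi$ be the map from this
component onto its semisimple adjoint quotient
$\bH=\bG_1\times\dots\times\bG_m$, and let $\pi_i$ be the projection
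to the simple factor $\bG_i$. The kernel of $\pi$ is solvable, and
$\Gamma$ acts on $\bH$ by algebraic automorphisms, through conjugation.

If $B$ is virtually solvable and has finite rank in $\Gamma$, then
Theorem~\ref{main} applies to $\pi_i(\Gamma^0)$ and
$\pi_i(B\cap\Gamma^0)$ for each $i$, by Remark~\ref{perm}. We write
$k_i$ for the resulting field.

\begin{thm}\label{general}
Let $\Gamma$ be a linear group that is a union of finitely many double
cosets of a virtually solvable subgroup. Then $\Gamma$ has normal
subgroups $N\le D$ such that:
\begin{enumerate}
\item $N$ is solvable, and $\Gamma/D$ is virtually abelian;
\item $D/N$ is a finite (possibly empty) direct product of simple
groups $\bG_i(k_i)^+$, where each $\bG_i$ is quasi-split over an
infinite subfield $k_i$ of $K$.
\end{enumerate}
\end{thm}
\begin{proof}
Take $N=\Gamma^0\cap\ker\pi$ and $D=[\Gamma^0,\Gamma^0]N$. By
Theorems~\ref{main} and~\ref{BT}(2), the commutator subgroup of
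$\pi_i(\Gamma^0)$ is $\bG_i(k_i)^+$. So $D/N$ is a subdirect product of
these nonabelian simple groups. It is therefore isomorphic to the
direct product of some of them.
\end{proof}

The theorem applies in particular to any linear group with a Tits
system whose Weyl group is finite and whose subgroup $B$ is solvable.

\begin{cor}
A finitely generated linear group that has a virtually solvable
subgroup of finite rank is virtually solvable.
\end{cor}
\begin{proof}
The group $\pi(\Gamma^0)$ is finitely generated and linear. By
Mal'cev's theorem \cite[Theorem 4.2]{W} it is residually finite, so it
has no infinite simple subgroup. Hence $D=N$.
\end{proof}

\section{Doubly transitive groups}\label{s:two}

Let $\Gamma$ be an infinite linear group, acting faithfully and doubly
transitively on a set $X$, with a virtually solvable point stabilizer
$B$. Then $X$ is infinite, $B$ is a maximal subgroup, and every
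nontrivial normal subgroup of $\Gamma$ is transitive. A nontrivial
abelian normal subgroup is therefore regular, and is its own
centralizer.

We begin with the counterpart of Huppert's theorem, which is
elementary.

\begin{prop}\label{affine}
If $\Gamma$ has a nontrivial solvable normal subgroup, then $X$ can be
identified with a field $F$ so that $\Gamma\le\AGaL_1(F)$. Moreover,
$\Gamma$ contains the translations and has finite image in $\Aut(F)$.
\end{prop}
\begin{proof}
The normal subgroup is transitive, so $\Gamma$ is virtually solvable.
By the Lie--Kolchin theorem, $\Gamma^0$ is triangularizable. Let $U$ be
the group of its unipotent elements. If $U=1$, then $\Gamma^0$ is
abelian, hence regular, and $B$ is finite; this is impossible. So the
center $A$ of $U$ is a regular normal subgroup, and $U=A$. Identify $X$
with $A$. The group $C=B\cap\Gamma^0$ is abelian, and is normal of
finite index in $B$.

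Since $B$ is transitive on the nonzero elements of $A$, the $B$-module
$A$ is irreducible. By Clifford's theorem it is a semisimple
$C$-module, whose homogeneous components are permuted by $B$.
Transitivity leaves room for only one component. So the ring $F$
generated by $C$ in $\operatorname{End}(A)$ is a field. Now $C$ has
finitely many orbits on the infinite set $A$. Hence $F$ is infinite,
and $A$ has finitely many one-dimensional $F$-subspaces. Thus
$\dim_FA=1$. Finally, $B$ normalizes $C$, so it acts semilinearly, and
$C$ acts linearly.
\end{proof}

\begin{thm}\label{twotrans}
Let $\Gamma$ be an infinite linear group in characteristic not $2$ or
$3$, acting faithfully and doubly transitively on $X$, with virtually
solvable point stabilizers. Then one of the following holds.
\begin{enumerate}
\item $X$ is a field $F$, and $\Gamma$ is a subgroup of $\AGaL_1(F)$
containing the translations.
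\item $X=\PP^1(k)$ for a field $k$, and
$\PSL_2(k)\le\Gamma\le\PGaL_2(k)$.
\item $X$ is the set of isotropic points of an isotropic hermitian form
in three variables over a quadratic extension $\ell/k$, and
$\PSU_3(\ell/k)\le\Gamma\le\PGaU_3(\ell/k)$.
\end{enumerate}
In each case $\Gamma$ induces a finite group of field automorphisms.
\end{thm}
\begin{proof}
By Proposition~\ref{affine}, we may assume that $\Gamma$ has no
nontrivial solvable normal subgroup. In the notation of
Subsection~\ref{ss:arb}, $\pi$ is then injective on $\Gamma^0$, and
$m\ge1$. By Theorem~\ref{main}, the closure of $\pi_i(B\cap\Gamma^0)$
is a Borel subgroup $\bB_i$ of $\bG_i$. The group $B$ permutes the
factors and normalizes $B\cap\Gamma^0$. So it stabilizes the Borel
subgroup $\bB_1\times\dots\times\bB_m$ of $\bH$. It is the full
stabilizer, since $B$ is maximal and $\pi(\Gamma^0)$ is dense.

We may thus identify $X$ with a $\Gamma$-orbit of Borel subgroups of
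$\bH$. By density, some two of them are opposite. By double
transitivity, any two distinct ones are opposite. In particular,
projection to $\bG_1$ is injective on $X$.

Write $k=k_1$. Since $\Gamma^0$ is transitive on $X$, the image of $X$
is the $\pi_1(\Gamma^0)$-orbit of $\bB_1$. By Theorem~\ref{BT}(2), this
is the set of all Borel $k$-subgroups of $\bG_1$. These are pairwise
opposite, so $\bG_1$ has $k$-rank one. Being quasi-split and absolutely
simple, it is one of the two groups at the end of
Example~\ref{ex:bruhat}, and $X$ is the set described in (2) or (3).

The action of $\Gamma^0$ on $X$ factors through $\pi_1$, so $\pi_1$ is
injective on $\Gamma^0$. Hence $S=[\Gamma^0,\Gamma^0]$ is a normal
subgroup of $\Gamma$ isomorphic to $\bG_1(k)^+$. It is doubly
transitive on $X$, so its centralizer in $\Gamma$ is trivial.
Therefore $S\le\Gamma\le\Aut(S)$, and $\Gamma$ acts on $X$ as it acts
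on the point stabilizers of $S$. Theorem~\ref{BT}(3) identifies
$\Aut(S)$ with $\PGaL_2(k)$ or $\PGaU_3(\ell/k)$. The last assertion
holds because $\Gamma^0$ has finite index and embeds in $\bG_1(k)$.
\end{proof}

\begin{rem}
Conversely, every doubly transitive group in the list that induces a
finite group of field automorphisms is linear over the field in
question, and has virtually solvable stabilizers. It would be
interesting to have the corresponding list in characteristics $2$ and
$3$, where the groups of Example~\ref{ex:sharp}(2) must be added.
\end{rem}

\begin{thebibliography}{GMS}

\bibitem[BDS]{BDS} Boelaert, L., De Medts, T. and Stavrova, A.,
\textit{Moufang sets and structurable division algebras},
arXiv:1603.00780.

\bibitem[B]{Bo} Borel, A., \textit{Linear algebraic groups}, 2nd ed.,
Graduate Texts in Mathematics \textbf{126}, Springer, 1991.

\bibitem[BT]{BT} Borel, A. and Tits, J., \textit{Homomorphismes
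``abstraits'' de groupes alg\'ebriques simples}, Ann. of Math.
\textbf{97} (1973), 499--571.

\bibitem[GG1]{GG1} Glasner, Y. and Gulko, D.D., \textit{Sharply
2-transitive linear groups}, Int. Math. Res. Not. (2014);
arXiv:1208.2427.

\bibitem[GG2]{GG2} \bysame, \textit{Non-split linear sharply
2-transitive groups}, arXiv:1608.04085.

\bibitem[GMS]{GMS} Glauberman, G., Mann, A. and Segev, Y., \textit{A
note on groups generated by involutions and sharply 2-transitive
groups}, Proc. Amer. Math. Soc. \textbf{143} (2015).

\bibitem[Gr]{Gr} Gr\"uninger, M., \textit{Special Moufang sets of
finite dimension}, arXiv:2409.07445.

\bibitem[Ho]{Ho} Holt, D.F., \textit{Doubly transitive groups with a
solvable one point stabilizer}, J. Algebra \textbf{44} (1977), 29--92.

\bibitem[Hu]{Hu} Huppert, B., \textit{Zweifach transitive, aufl\"osbare
Permutationsgruppen}, Math. Z. \textbf{68} (1957), 126--150.

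\bibitem[Kn]{Kn} Knop, F., \textit{Mehrfach transitive Operationen
algebraischer Gruppen}, Arch. Math. \textbf{41} (1983), 438--446.

\bibitem[Kr]{Kr} Kramer, L., \textit{Two-transitive Lie groups},
J. Reine Angew. Math. \textbf{563} (2003), 83--113.

\bibitem[LP]{LP} Larsen, M. and Pink, R., \textit{Finite subgroups of
algebraic groups}, J. Amer. Math. Soc. \textbf{24} (2011), 1105--1158.

\bibitem[S]{St} Steinberg, R., \textit{Automorphisms of classical Lie
algebras}, Pacific J. Math. \textbf{11} (1961), 1119--1129.

\bibitem[Tim]{Ti} Timmesfeld, F.G., \textit{Abstract root subgroups and
simple groups of Lie-type}, Monographs in Mathematics \textbf{95},
Birkh\"auser, 2001.

\bibitem[T]{T} Tits, J., \textit{Algebraic and abstract simple groups},
Ann. of Math. \textbf{80} (1964), 313--329.

\bibitem[V]{V} Vinberg, E.B., \textit{Rings of definition of dense
subgroups of semisimple linear groups}, Math. USSR Izv. \textbf{5}
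(1971), 45--55.

\bibitem[W]{W} Wehrfritz, B.A.F., \textit{Infinite linear groups},
Springer, 1973.

\end{thebibliography}
\end{document}
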